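\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{framed}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\Dyes}{\mathcal{D}_{yes}}
\newcommand{\Dno}{\mathcal{D}_{no}}
\newcommand{\fyes}{\boldsymbol{f}_{yes}}
\newcommand{\fno}{\boldsymbol{f}_{no}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\bs}{\boldsymbol{s}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\bi}{\boldsymbol{i}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\bp}{\boldsymbol{p}}
\newcommand{\bJ}{\boldsymbol{J}}
\newcommand{\bI}{\boldsymbol{I}}
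\newcommand{\bK}{\boldsymbol{K}}
\newcommand{\bU}{\boldsymbol{U}}
\newcommand{\bZ}{\boldsymbol{Z}}

\begin{document}
\title{Nearly optimal algorithms and lower bounds\\ for adaptive monotonicity testing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a factor of $O(\log^2 n)$, how many queries are needed to tell whether a function $f:\zo^n\to\zo$ is monotone or $\eps$-far from monotone, for every $\eps$ between $2^{-\sqrt n/2}$ and a universal constant.

{\bf Lower bound:}
Every adaptive tester with two-sided error makes $\Omega(\sqrt n/(\eps\log n))$ queries. The best earlier bound, due to Chen, Chen, Cui, Pires and Stockwell, was $\Omega(n^{1/2-c})$ for each constant $c>0$, at a distance that depends on $c$. We also show that non-adaptive testers need $\tilde\Omega(\min\{\sqrt n/\eps^2,\,n/\eps\})$ queries, which matches the known non-adaptive algorithms in both parameters.

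{\bf Upper bound:}
We give an adaptive tester with one-sided error that makes $O(\sqrt n\log n/\eps)$ queries, improving on the $\tilde O(\sqrt n/\eps^2)$ bound of Khot, Minzer and Safra. Adaptivity therefore helps: at $\eps=1/\sqrt n$ it lowers the query complexity from $\tilde\Theta(n^{3/2})$ to $\tilde\Theta(n)$.
\end{abstract}

\section{Introduction}

Monotonicity of Boolean functions is one of the oldest problems in property testing. A function $f:\zo^n\to\zo$ is \emph{monotone} if $f(x)\le f(y)$ whenever $x\preceq y$ in the coordinate-wise order. Write $\eps_f$ for the least fraction of values of $f$ that must be changed to make it monotone, and call $f$ \emph{$\eps$-far from monotone} if $\eps_f>\eps$. An \emph{$\eps$-tester} is a randomized algorithm with the following guarantee:
\begin{quote}
{\it After querying $f$ at points of its choice, it accepts if $f$ is monotone and rejects if $f$ is $\eps$-far from monotone, erring with probability at most $1/3$ in either case.}
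\end{quote}
A tester is \emph{non-adaptive} if it chooses all its queries before seeing any answer, and \emph{one-sided} if it never rejects a monotone function.

Goldreich {\it et al.}~\cite{GGL+00} showed that $O(n/\eps)$ random edges of the hypercube suffice. Chakrabarty and Seshadhri~\cite{CS13} obtained the first sublinear bound, $\tilde O(n^{7/8}\eps^{-3/2})$. Chen, Servedio and Tan~\cite{CST14} improved the dependence on $n$ with an $\tilde O(n^{5/6}\eps^{-4})$-query tester, and Khot, Minzer and Safra~\cite{KMS18} reached $\tilde O(\sqrt n/\eps^2)$. All of these testers are non-adaptive and one-sided, and no better bound has been known for adaptive testers.

Lower bounds have mostly been studied for constant $\eps$. Fischer {\it et al.}~\cite{FLN+02} proved that one-sided non-adaptive testers need $\Omega(\sqrt n)$ queries. For two-sided non-adaptive testers the first polynomial bound was the $\tilde\Omega(n^{1/5})$ of \cite{CST14}, later raised to $\Omega(n^{1/2-c})$ \cite{CDST15} and $\tilde\Omega(\sqrt n)$ \cite{CWX17}. For adaptive testers, Belovs and Blais~\cite{BB16} proved $\tilde\Omega(n^{1/4})$, and Chen, Waingarten and Xie~\cite{CWX17} proved $\tilde\Omega(n^{1/3})$. Recently Chen, Chen, Cui, Pires and Stockwell~\cite{CCC+25} showed that for each constant $c>0$ there is an $\eps_c>0$ for which $\Omega(n^{1/2-c})$ queries are needed. They also proved an $\tilde\Omega(\sqrt n)$ bound for testers with a constant number of rounds of adaptivity.

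We improve both the best lower bound and the best algorithm, and the two new bounds agree up to a factor of $O(\log^2n)$.

\medskip
{\bf Our lower bound.} The first result covers both adaptive and non-adaptive testers.

\begin{theorem}\label{thm:lb}
There is a universal constant $\eps_0>0$ such that the following holds for all sufficiently large $n$ and all $2^{-\sqrt n/2}\le\eps\le\eps_0$.
\begin{enumerate}
\item[(i)] Every $\eps$-tester, even an adaptive and two-sided one, makes $\Omega\big(\sqrt n/(\eps\log n)\big)$ queries.
\item[(ii)] Every non-adaptive $\eps$-tester, even a two-sided one, makes $\Omega\big(\min\{\sqrt n/\eps^2,\,n/\eps\}/\log^2n\big)$ queries.
\end{enumerate}
\end{theorem}

In \cite{CCC+25} the distance $\eps_c$ tends to $0$ with $c$. Part (i) gives $\Omega(\sqrt n/\log n)$ at the single distance $\eps_0$, with no limit on the number of rounds. Part (ii) shows that the better of the testers of \cite{GGL+00} and \cite{KMS18} is optimal among non-adaptive testers, up to polylogarithmic factors. (See \cite{KMS18} for a discussion of optimality within the narrower class of pair testers.)

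A reduction from \cite{CST14} carries the bound over to hypergrids, where the best known tester makes $n^{1/2+o(1)}$ queries for constant $\eps$ \cite{BCS23}.

\begin{theorem}\label{thm:grid}
For every $R\ge2$, any adaptive two-sided algorithm that tests whether $f:[R]^n\to\zo$ is monotone or $(\eps_0/2)$-far from monotone makes $\Omega(\sqrt n/\log^{3/2}n)$ queries.
\end{theorem}

\medskip
{\bf Our algorithm.} The linear dependence on $1/\eps$ in Theorem~\ref{thm:lb}(i) can be attained.

\begin{theorem}\label{thm:alg}
For all $n\ge2$ and $0<\eps<1$ there is a one-sided adaptive $\eps$-tester that makes $O(\sqrt n\log n/\eps)$ queries.
\end{theorem}

Adaptivity was known to help under a promise on the input, namely for regular linear threshold functions \cite{BB16} and for functions of small total influence \cite{CS19}. Whether it helps in general was left open; see \cite{CS19,CCC+25}. In the range of Theorem~\ref{thm:lb}, our results show that it saves a factor of $\min\{1/\eps,\sqrt n\}$, up to powers of $\log n$. We do not determine the exact power of $\log n$ in either model.

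\subsection{The lower bound approach}

{\bf Background.} The polynomial adaptive lower bounds of \cite{BB16,CWX17,CCC+25} are built from Talagrand's random DNF \cite{Tal96}. As observed in \cite{BB16,CWX17}, the points that satisfy exactly one term fall into mutually incomparable regions, and a separate function can be planted in each region. In \cite{CCC+25} the planted functions are random constants in the yes case. In the no case each is $x_s$ or $1-x_s$, for one secret coordinate $s$ shared by all regions. A tester learns nothing unless $s$ is \emph{dangerous}, meaning that two queries in the same region differ at $s$. We adopt this framework.

The difficulty is to keep the set of dangerous coordinates small. A term only restrains moves in one direction, and an adaptive tester can exploit this. The remedy in \cite{CWX17,CCC+25} is to nest alternating levels of terms and clauses. More levels give a better exponent, but each level costs a constant factor in the distance.

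\medskip
{\bf This work.} We use a single DNF and change its inputs. Hide $m$ disjoint random blocks of $b$ coordinates each, and feed the majorities of the blocks to a Talagrand DNF with terms of width about $\sqrt m$. For constant $\eps$, both $m$ and $b$ are about $\sqrt n$. Call a block \emph{tight} if its majority is $1$ by the smallest possible margin. A region consists of points that satisfy a unique term, have a unique tight block in that term, and take prescribed values on that block. The regions are incomparable, and they cover a fraction $\Theta(\sqrt{m/b})$ of the cube.

The case $m=1$ resembles a construction of Pallavoor, Raskhodnikova and Waingarten~\cite{PRW22}, who plant random functions in the middle layer of a hidden majority. The role of the DNF is to amplify the effect of the rare tight blocks, using the noise sensitivity studied by Mossel and O'Donnell~\cite{MO03}.

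Two points in the same region agree \emph{exactly} on one of the $m$ blocks, which restrains moves in both directions. Because there are so few blocks, a union bound shows that any fixed set of $q=O(b/\log n)$ queries has few dangerous coordinates, except with probability $2^{-\Omega(b)}$. A second union bound then covers all $2^q$ leaves of a decision tree. We never need to track what an adaptive tester has learned.

\subsection{The approach of our algorithm}

The tester of \cite{KMS18} takes a random directed walk from a uniform point and compares the two ends. Its analysis uses a directed isoperimetric inequality to find many violated edges, and then chooses a walk length at which most of their endpoints are \emph{persistent}, meaning that the walk is unlikely to change the value of $f$. If the endpoints form a $\sigma$ fraction of the cube, this length is about $\sigma\sqrt n$. So $\sigma$ is paid for twice, once to hit an endpoint and once through the shortness of the walk. This is the source of the factor $1/\eps^2$.

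We show that an endpoint that is not persistent is easier to find. Suppose that $f(v)=1$, that upward walks from $v$ stay at value $1$, and that downward walks from $v$ reach value $0$ after about $2^j$ steps. On a random path through $v$, the function then looks like a threshold located within distance $2^j$ of $v$. Binary search over $\sqrt n$ consecutive points of the path narrows the position of $v$ down to $2^j$ candidates. This samples $v$ about $\sqrt n/2^j$ times more often than the uniform distribution does. A fresh walk of length $2^j$ from $v$ crosses a given edge at $v$ with probability about $2^j/n$. The product of these two quantities is $1/\sqrt n$, whatever the value of $j$. For the walk to reveal a violation, the other endpoint of the edge must be persistent at that length. We arrange this by assigning each violated edge to its less persistent endpoint, and the inequality of \cite{KMS18,PRW22} holds for every assignment.

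Binary search was used for monotonicity testing in \cite{BB16} and \cite{CS19}. The tester of \cite{CS19} searches an undirected walk for an influential edge and checks whether that edge is violated. Ours uses the intermediate stages of the search to choose starting points for new directed walks.

\medskip
{\bf Organization of this paper.} Section~\ref{sec:lb} defines the hard distributions and proves Theorem~\ref{thm:lb}, using three lemmas about random blocks that are proved in Section~\ref{sec:blocks}. Section~\ref{sec:grid} treats hypergrids. Section~\ref{sec:alg}, which can be read independently of Sections~\ref{sec:lb}--\ref{sec:grid}, proves Theorem~\ref{thm:alg}.

\subsection{Preliminaries}

Boldface letters denote random variables, $[n]=\{1,\dots,n\}$, and $\log$ is to base $2$. We write $|x|$ for the Hamming weight of $x$, and $\Delta(x,y)$ for the set of coordinates where $x$ and $y$ differ. The point $x^{\oplus S}$ is $x$ with the coordinates in $S$ flipped, and $x^{\oplus s}=x^{\oplus\{s\}}$. A pair $x\preceq y$ is \emph{violated} if $f(x)=1$ and $f(y)=0$; it is a \emph{violated edge} if also $|\Delta(x,y)|=1$. A \emph{path} is a maximal chain of the hypercube, from the all-zeros point to the all-ones point. We use Chernoff and Hoeffding bounds (the latter also for sampling without replacement), and the following consequences of Stirling's formula.

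\begin{fact}\label{fact:bin}
For $p\in[1/4,3/4]$, each value of $\Bin(a,p)$ has probability $O(1/\sqrt a)$. If $pa$ is an integer, that value has probability $\Omega(1/\sqrt a)$. Also, $\binom at=\Theta(2^a/\sqrt a)$ for integers $0\le t\le a$ with $|t-a/2|\le\sqrt a$.
\end{fact}

A pair of distributions $(\Dyes,\Dno)$ over functions is \emph{$\delta$-separated} if $\Dyes$ is supported on monotone functions and a draw $f$ from $\Dno$ has $\eps_f\ge\delta$ with probability at least $1/2$. The \emph{advantage} of an algorithm is its acceptance probability under $\Dyes$ minus its acceptance probability under $\Dno$. We use Yao's principle \cite{Yao77} in the following form.

\begin{fact}\label{fact:yao}
Suppose that $(\Dyes,\Dno)$ is $\delta$-separated with $\delta>\eps$, and that every deterministic algorithm with at most $q$ queries has advantage at most $1/3$. Then every $\eps$-tester makes $\Omega(q)$ queries. The same holds with ``non-adaptive'' inserted in both the hypothesis and the conclusion.
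\end{fact}

Indeed, a constant number of repetitions reduces the error of a tester to $1/10$. Its advantage is then at least $0.9-0.55>1/3$, and some setting of its coins does at least as well.

A point $y\in\zo^a$ \emph{satisfies} a term $T\subseteq[a]$ if $y_j=1$ for all $j\in T$. The next lemma is a version of the standard calculation for Talagrand's DNF \cite{Tal96}.

\begin{lemma}\label{lem:terms}
For integers $1\le k\le\sqrt a$ there are $N\ge2^k/24$ terms $T_1,\dots,T_N\subseteq[a]$ of size $k$ with the following property. For each $i$, a uniform point of $\zo^a$ satisfies $T_i$ and no other term with probability at least $2^{-k-1}$.
\end{lemma}

\begin{proof}
Draw $N_0=\lceil2^k/12\rceil$ independent uniform $k$-subsets of $[a]$. Two of them, $T$ and $T'$, satisfy
\[
\E\big[2^{|T\cap T'|}\big]=\E\sum_{S\subseteq T}\mathbf 1[S\subseteq T']\le(1+k/a)^k\le e .
\]
Hence $\sum_{i'\ne i}2^{-|T_{i'}\setminus T_i|}$ has expectation at most $(N_0-1)2^{-k}e<1/4$. By Markov's inequality, in some outcome this sum is at most $1/2$ for at least $N_0/2$ indices $i$. Keep only those terms. For a kept term $T_i$, the sum bounds the probability that a uniform point satisfying $T_i$ also satisfies another term.
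\end{proof}

\section{The lower bound: Proof of Theorem~\ref{thm:lb}}\label{sec:lb}

Throughout Sections~\ref{sec:lb} and~\ref{sec:blocks}, $n$ is sufficiently large. Fix an integer $1\le m\le\sqrt n/2$. Let $b$ be the largest odd integer with $mb\le n/2$, and put $M=mb$ and $k=\lfloor\sqrt m\rfloor$. Then
\begin{equation}\label{eq:params}
\frac{n}{4m}\le b\le\frac n{2m},\qquad m\le\frac{\sqrt n}2\le b,\qquad\frac n4\le M\le\frac n2 .
\end{equation}
All implied constants and $o(1)$ terms below are uniform in $m$. Fix terms $T_1,\dots,T_N\subseteq[m]$ of size $k$ as in Lemma~\ref{lem:terms}.

View $z\in\zo^M$ as a list of $m$ blocks $z^1,\dots,z^m\in\zo^b$. We say that $z$ satisfies $T_i$ if $|z^j|\ge(b+1)/2$ for all $j\in T_i$. When $z$ satisfies exactly one term $T_i$, a block $j$ is \emph{critical} for $z$ if $j\in T_i$ and $|z^j|=(b+1)/2$. Let $W$ be the set of points that satisfy exactly one term and have exactly one critical block. The \emph{label} of $z\in W$ is $\lambda(z)=(j,z^j)$, where $j$ is its critical block. For a table $h:[m]\times\zo^b\to\zo$, define
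\[
G_h(z)=\begin{cases}
0&\text{if $z$ satisfies no term},\\
0&\text{if $z$ satisfies exactly one term and has two or more critical blocks},\\
h(\lambda(z))&\text{if $z\in W$},\\
1&\text{otherwise}.
\end{cases}
\]

For an injection $\pi:[M]\to[n]$ and $x\in\zo^n$, let $x_\pi=(x_{\pi(1)},\dots,x_{\pi(M)})$. Draw a uniform injection $\bpi$, then a uniform coordinate $\bs$ outside its image, and independently a uniform table $\bh$. The distributions $\Dyes$ and $\Dno$ are those of
\[
\fyes(x)=G_{\bh}(x_{\bpi})\qquad\text{and}\qquad\fno(x)=G_{\bh\oplus x_{\bs}}(x_{\bpi}).
\]
Here $h\oplus0=h$, and $h\oplus1$ is the complement of the table $h$. We write $\bJ_j\subseteq[n]$ for the image of the $j$-th block under $\bpi$. The following propositions hold for universal constants $c_1,c_2\in(0,1)$.

\begin{proposition}\label{prop:far}
The pair $(\Dyes,\Dno)$ is $(c_1m/\sqrt n)$-separated.
\end{proposition}

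\begin{proposition}\label{prop:adaptive}
Every deterministic algorithm with at most $c_2n/(m\log n)$ queries has advantage at most $1/10$.
\end{proposition}

\begin{proposition}\label{prop:nonadaptive}
Every deterministic non-adaptive algorithm with at most $c_2n^{3/2}/(m^2\log^2n)$ queries has advantage at most $1/10$.
\end{proposition}

Set $\eps_0=c_1/8$. For $c_1/(8\sqrt n)\le\eps\le\eps_0$, take $m=\lfloor\eps\sqrt n/c_1\rfloor+1$. Then $m\le\sqrt n/2$, $m=O(\eps\sqrt n)$ and $c_1m/\sqrt n>\eps$. The three propositions and Fact~\ref{fact:yao} give the bounds $\Omega(\sqrt n/(\eps\log n))$ and $\Omega(\sqrt n/(\eps^2\log^2n))$, which proves Theorem~\ref{thm:lb} in this range. We prove the propositions next, and handle smaller $\eps$ in Section~\ref{sec:small}.

\subsection{Proof of Proposition~\ref{prop:far}}

\begin{lemma}\label{lem:monotone}
Comparable points of $W$ have the same label, and $G_h$ is monotone for every $h$.
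\end{lemma}

\begin{proof}
Let $z\preceq z'$. Every term satisfied by $z$ is satisfied by $z'$. Suppose that each of the two points satisfies exactly one term, necessarily the same one. If $j$ is critical for $z'$, then
\[
(b+1)/2\le|z^j|\le|(z')^j|=(b+1)/2 .
\]
So $j$ is critical for $z$ as well, and $z^j=(z')^j$. This proves the first claim.

Now let $z\preceq z'$ with $G_h(z)=1$, so that both points satisfy some term. If $z'$ satisfies two or more terms, then $G_h(z')=1$. Otherwise both points satisfy exactly one term, and $z$ has at most one critical block. By the previous paragraph, either $z'$ has no critical block, or both points lie in $W$ and have the same label. In both cases $G_h(z')=1$.
\end{proof}

It follows that $\fyes$ is always monotone. To analyze $\fno$, let $\mu$ be the uniform measure on $\zo^M$. Since $b$ is odd, the block majorities of a uniform point are independent unbiased bits. By Lemma~\ref{lem:terms}, exactly one term is satisfied with probability at least $N2^{-k-1}\ge1/48$. Conditioned on all the majorities, each block of majority $1$ has weight $(b+1)/2$ independently with probability
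\[
\tau=2^{1-b}\binom b{(b+1)/2}=\Theta(1/\sqrt b).
\]
By \eqref{eq:params}, $k\tau=\Theta(m/\sqrt n)$, which is $O(1)$. Therefore
\[
\mu(W)\ge\tfrac1{48}\,k\tau(1-\tau)^{k-1}=\Omega(m/\sqrt n).
\]

Let $W_h=\{z\in W:h(\lambda(z))=1\}$. The sets $W_h$ and $W_{h\oplus1}$ partition $W$, so $\mu(W_{\bh})\ge\mu(W)/2$ with probability at least $1/2$. Every $x$ with $x_{\bs}=0$ and $x_{\bpi}\in W_{\bh}$ has $\fno(x)=1$ and $\fno(x^{\oplus\bs})=0$. This gives $\mu(W_{\bh})2^{n-1}$ vertex-disjoint violated edges, and a monotone function must disagree with $\fno$ on an endpoint of each. So with probability at least $1/2$ the distance is at least $\mu(W)/4=\Omega(m/\sqrt n)$. \qed

\subsection{Proof of Proposition~\ref{prop:adaptive}}

View a deterministic $q$-query algorithm $\calT$ as a decision tree with at most $2^q$ leaves. Let $X_\nu$ be the set of points queried on the way to the leaf $\nu$. Given $\pi$ and $s$, a \emph{collision} is a pair $x,y\in\zo^n$ such that $x_\pi,y_\pi\in W$, $\lambda(x_\pi)=\lambda(y_\pi)$ and $x_s\ne y_s$.

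\begin{lemma}\label{lem:collision}
The advantage of $\calT$ is at most the probability that its queries, when it is run on $\fyes$, contain a collision for $(\bpi,\bs)$.
\end{lemma}

\begin{proof}
Fix $\pi$, $s$ and a leaf $\nu$ such that $X_\nu$ contains no collision. Define a table $g$ as follows. If a label equals $\lambda(x_\pi)$ for some $x\in X_\nu$ with $x_\pi\in W$, its entry is $x_s$. All other entries are $0$. This is well defined because there is no collision. For every table $h$ and every $x\in X_\nu$ we have $G_{h\oplus x_s}(x_\pi)=G_{h\oplus g}(x_\pi)$. As $\bh\oplus g$ is uniform, $\fyes$ and $\fno$ reach $\nu$ with the same probability. Sum over the accepting leaves without a collision, and average over $\pi$ and $s$.
\end{proof}

For $X\subseteq\zo^n$, define the \emph{dangerous set}
\[
D(X,\bpi)=\bigcup\big\{\Delta(x,y):\ x,y\in X\text{ agree on $\bJ_j$ for some $j\in[m]$}\big\}.
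\]
Points with the same label agree on a block, so a collision in $X$ forces $\bs\in D(X,\bpi)$. The main step is the following tail bound, which we prove in Section~\ref{sec:blocks}.

\begin{lemma}\label{lem:danger}
For every fixed set $X$ of at most $q$ points,
\[
\Pr\big[|D(X,\bpi)|\ge n/50\big]\le2(qm+1)^q\,e^{-b/100}.
\]
\end{lemma}

Take $c_2\le1/2000$ and $q\le c_2n/(m\log n)$. Then $q\le4c_2b/\log n$ and $2(qm+1)\le n^2$. By a union bound, the probability that \emph{some} leaf $\nu$ has $|D(X_\nu,\bpi)|\ge n/50$ is at most
\[
2^q\cdot2(qm+1)^qe^{-b/100}\le2\cdot2^{8c_2b}e^{-b/100}\le2e^{-b/200}=o(1).
\]
The leaf reached by $\fyes$ and its dangerous set are determined by $(\bpi,\bh)$. Conditioned on $(\bpi,\bh)$, the coordinate $\bs$ is uniform on a set of size at least $n/2$. So the probability of a collision is at most $o(1)+(n/50)/(n/2)\le1/10$, and Lemma~\ref{lem:collision} finishes the proof. \qed

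\subsection{Proof of Proposition~\ref{prop:nonadaptive}}

A non-adaptive algorithm has a further obstacle: it cannot search for $W$. The next two lemmas are proved in Section~\ref{sec:blocks}.

\begin{lemma}\label{lem:avoid}
For every $D\subseteq[n]$ and every map $\phi:D\to[m]$,
\[
\Pr\big[i\notin\bJ_{\phi(i)}\text{ for all }i\in D\big]\le2e^{-b|D|/(2n)}.
\]
\end{lemma}

\begin{lemma}\label{lem:hit}
For every fixed $x\in\zo^n$, $\Pr[x_{\bpi}\in W]=O(m/\sqrt n)$.
\end{lemma}

We also need a covering lemma, whose proof is a standard ball-growing argument (cf.~\cite{Awe85}).

\begin{lemma}\label{lem:cover}
Let $X\subseteq\zo^n$ have $q\ge1$ points, and let $r\ge1$. There are sets $V_1,\dots,V_n\subseteq X$ with $\sum_i|V_i|\le2qr(\log q+1)$ and the following property. If $x,y\in X$ satisfy $|\Delta(x,y)|\le r$ and $x_i\ne y_i$, then $V_i$ contains $x$ or $y$.
\end{lemma}

\begin{proof}
Start with $Y=X$ and all $V_i$ empty, and repeat the following step while $Y$ is nonempty. Pick $c\in Y$, and let $Y_t=\{y\in Y:|\Delta(c,y)|\le tr\}$. Take the least $t\ge0$ with $|Y_{t+1}|\le2|Y_t|$. Then $2^t\le|Y_t|\le q$. Add each $y\in Y_{t+1}$ to $V_i$ for all $i\in\Delta(c,y)$, and delete $Y_t$ from $Y$.

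A step makes at most $2|Y_t|(t+1)r$ insertions, which gives the size bound. If $|\Delta(x,y)|\le r$, consider the first step that deletes $x$ or $y$. Both points lie in $Y_{t+1}$ at that step. If $x_i\ne y_i$, one of them differs from $c$ at $i$ and is added to $V_i$.
\end{proof}

Let $X$ be the query set, of size $q\le n^2$, and put $r=\lceil12(n/b)\ln n\rceil=O(m\log n)$. By Lemma~\ref{lem:avoid} with constant $\phi$, two points at distance more than $r$ agree on a given block with probability at most $2n^{-6}$. So the probability that some such pair in $X$ is a collision is at most $2q^2mn^{-6}=o(1)$.

Take $V_1,\dots,V_n$ from Lemma~\ref{lem:cover}. If a pair at distance at most $r$ is a collision, then some $x\in V_{\bs}$ has $x_{\bpi}\in W$. Since $\Pr[\bs=i\mid\bpi]\le2/n$, Lemma~\ref{lem:hit} bounds the probability of this event by
\[
\sum_{i=1}^n\sum_{x\in V_i}\frac2n\Pr[x_{\bpi}\in W]=O\Big(qr\log n\cdot\frac1n\cdot\frac m{\sqrt n}\Big)=O\Big(\frac{qm^2\log^2n}{n^{3/2}}\Big).
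\]
This is at most $1/20$ if $c_2$ is small enough. Lemma~\ref{lem:collision} finishes the proof. \qed

\subsection{Smaller values of $\eps$}\label{sec:small}

It remains to treat $2^{-\sqrt n/2}\le\eps<c_1/(8\sqrt n)$. We hide one hard instance among many monotone ones, placed in incomparable regions. Such regions are also used to reach this range of $\eps$ in Naik's work on testing from quantum examples~\cite{Nai26}.

Let $(\Dyes,\Dno)$ be the pair above with $m=1$, on $\lceil n/2\rceil$ variables. It is $\delta$-separated for $\delta=c_1/\sqrt n$. Every algorithm with at most $Q$ queries has advantage at most $1/10$, for an integer $Q=\Omega(n/\log n)$ in the adaptive case and $Q=\Omega(n^{3/2}/\log^2n)$ in the non-adaptive case.

Let $k'$ be the largest integer with $2^{-k'-1}\delta>\eps$. Then $1\le k'\le\log(1/\eps)\le\sqrt{\lfloor n/2\rfloor}$ and $2^{k'}\ge\delta/(4\eps)$. Lemma~\ref{lem:terms} provides $N'=\Omega(1/(\eps\sqrt n))$ terms of size $k'$ on $\lfloor n/2\rfloor$ new variables $y$. Given functions $f_1,\dots,f_{N'}$, define
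\[
F(y,x)=\begin{cases}
0&\text{if $y$ satisfies no term},\\
f_i(x)&\text{if $y$ satisfies the $i$-th term and no other},\\
1&\text{if $y$ satisfies two or more terms}.
\end{cases}
\]
If every $f_i$ is monotone then so is $F$. Restricting $y$ shows that $\eps_F\ge2^{-k'-1}\eps_{f_i}$ for each $i$. Pick $\bi\in[N']$ uniformly, and draw the functions other than $f_{\bi}$ independently from $\Dyes$. Draw $f_{\bi}$ from $\Dyes$ in the yes case and from $\Dno$ in the no case. The resulting pair of distributions of $F$ is $(2^{-k'-1}\delta)$-separated.

Let $\calT$ be a deterministic algorithm that makes at most $N'Q/10$ queries to $F$. Define an algorithm $\calT'$ for the original pair as follows. It draws $\bi$ and the other functions itself, uses its oracle as $f_{\bi}$, and simulates $\calT$, except that it rejects if $\calT$ needs more than $Q$ values of $f_{\bi}$. It is non-adaptive if $\calT$ is, and its advantage is at most $1/10$. In the yes case $\bi$ is independent of $F$, so $\calT$ needs at most $Q/10$ values of $f_{\bi}$ in expectation, and the cutoff occurs with probability at most $1/10$. In the no case the cutoff can only lower the acceptance probability. Hence $\calT$ has advantage at most $1/5$.

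Fact~\ref{fact:yao} gives a lower bound of $\Omega(N'Q)$. This is $\Omega(\sqrt n/(\eps\log n))$ for adaptive testers and $\Omega(n/(\eps\log^2n))$ for non-adaptive ones, which completes the proof of Theorem~\ref{thm:lb}.

\section{Three lemmas about random blocks}\label{sec:blocks}

We begin with Lemma~\ref{lem:avoid}, since the bound on the dangerous set depends on it.

\begin{proof}[Proof of Lemma~\ref{lem:avoid}]
Color the coordinates in $[n]$ independently. A coordinate receives each color $j\in[m]$ with probability $b/(2n)$, and otherwise stays uncolored. Let $\mathcal E$ be the event that no color is used more than $b$ times. Each color is used $b/2$ times in expectation, so a Chernoff bound and \eqref{eq:params} give $\Pr[\mathcal E]\ge1-me^{-b/6}\ge1/2$.

Conditioned on $\mathcal E$, enlarge the color classes to disjoint sets of size $b$ by adding uniformly random uncolored coordinates. The law of the resulting tuple of sets is invariant under permutations of $[n]$, so it is the law of $(\bJ_1,\dots,\bJ_m)$. A coordinate outside the $j$-th enlarged set did not receive color $j$. The probability in the lemma is therefore at most
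\[
\frac{\Pr[\text{no $i\in D$ receives color $\phi(i)$}]}{\Pr[\mathcal E]}\le2\Big(1-\frac b{2n}\Big)^{|D|}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:danger}]
A \emph{record} declares each $x\in X$ to be a root, or else gives it a parent $p(x)\in X$ and an index $j(x)\in[m]$. There are at most $(qm+1)^q$ records. The \emph{support} of a record is the union of the sets $\Delta(x,p(x))$ over its non-roots. The record is \emph{valid} if every non-root $x$ agrees with $p(x)$ on $\bJ_{j(x)}$. Note that the support does not depend on $\bpi$.

Given $\bpi$, join two points of $X$ if they agree on some block. A rooted spanning forest of this graph yields a valid record. If two joined points differ at coordinate $i$, then so do two consecutive points on the forest path between them. Hence the support of this record contains $D(X,\bpi)$. It thus suffices to bound the probability that some record with support of size at least $n/50$ is valid.

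Fix such a record, with support $D$. For each $i\in D$ choose a non-root $x$ with $i\in\Delta(x,p(x))$, and set $\phi(i)=j(x)$. If the record is valid, then $i\notin\bJ_{\phi(i)}$ for all $i\in D$. By Lemma~\ref{lem:avoid} this has probability at most $2e^{-b/100}$. A union bound over the records completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hit}]
Suppose first that $|x|\notin[n/4,3n/4]$. By Hoeffding's inequality, a given block of $x_{\bpi}$ has weight $(b+1)/2$ with probability $e^{-\Omega(b)}$. So $\Pr[x_{\bpi}\in W]\le me^{-\Omega(b)}=O(m/\sqrt n)$.

Now let $p=|x|/n\in[1/4,3/4]$, and let $\mu_t$ be the fraction of the weight-$t$ points of $\zo^M$ that lie in $W$. Conditioned on its weight, $x_{\bpi}$ is uniform, so
\[
\Pr[x_{\bpi}\in W]=\sum_t\Pr\big[|x_{\bpi}|=t\big]\,\mu_t .
\]
Both $M$ and $n-M$ are at least $n/4$. By Fact~\ref{fact:bin}, for every $t$,
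\[
\Pr\big[|x_{\bpi}|=t\big]=\frac{\Pr[\Bin(M,p)=t]\cdot\Pr[\Bin(n-M,p)=|x|-t]}{\Pr[\Bin(n,p)=|x|]}=O(1/\sqrt n).
\]

It remains to show that $\sum_t\mu_t=O(m)$, which we do by an LYM-type count. Take a uniform path in $\zo^M$. Its point of weight $t$ lies in $W$ with probability $\mu_t$. Condition on this point being some $z\in W$, with critical block $j$. That block has $(b-1)/2$ zeros, so the next step changes it with probability at least $(b-1)/(2M)$. If this happens, no later point of the path has the label of $z$, and by Lemma~\ref{lem:monotone} no later point lies in $W$. A path has at most one last point in $W$. Hence $\sum_t\mu_t\le2M/(b-1)\le3m$.
\end{proof}

\section{The lower bound on hypergrids}\label{sec:grid}

On $[R]^n$, monotonicity refers to the coordinate-wise order, and distance to the uniform measure. We prove Theorem~\ref{thm:grid} using the reduction of \cite{CST14}, and include the short argument to make clear that it applies to adaptive testers.

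\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Let $u=\lceil\log n\rceil\ge2$ and $n'=\lfloor n/u\rfloor$. Define $\theta:[R]^u\to\zo$ by looking at the first coordinate of $a$ that differs from $(R+1)/2$. Set $\theta(a)=0$ if that coordinate is less than $(R+1)/2$. Set $\theta(a)=1$ if it is greater, or if there is no such coordinate. This is a threshold in the lexicographic order, so it is monotone. Applying $t\mapsto R+1-t$ to that first coordinate splits $[R]^u$, except for at most one point, into pairs $a\preceq a'$ with $\theta(a)=0$ and $\theta(a')=1$.

Write a point of $[R]^n$ as $(a^1,\dots,a^{n'},c)$, where each $a^i\in[R]^u$ and $c$ holds the leftover coordinates. For $f:\zo^{n'}\to\zo$, let
\[
F(a^1,\dots,a^{n'},c)=f\big(\theta(a^1),\dots,\theta(a^{n'})\big).
\]
If $f$ is monotone then so is $F$. Choosing a value of $c$ and one pair for each $a^i$ gives a copy of the poset $\zo^{n'}$ on which $F$ equals $f$. These copies are disjoint, and they cover at least a fraction $1-n'R^{-u}\ge1/2$ of the grid. So $\eps_F\ge\eps_f/2$.

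A query to $F$ is answered with one query to $f$. An $(\eps_0/2)$-tester for the grid thus yields an $\eps_0$-tester for $\zo^{n'}$ with the same number of queries. By Theorem~\ref{thm:lb}(i), this number is $\Omega(\sqrt{n'}/\log n')=\Omega(\sqrt n/\log^{3/2}n)$.
\end{proof}

\section{The algorithm}\label{sec:alg}

We may assume that $n\ge2^{16}$, since for smaller $n$ the edge tester of \cite{GGL+00} makes $O(1/\eps)$ queries. Let $L=2^\ell$ be the largest power of two that is at most $\sqrt n/256$. Fix $f:\zo^n\to\zo$.

\subsection{Probes and persistence}

Call a coordinate $i$ \emph{forward} for $v$ if $v_i\ne f(v)$, and \emph{backward} for $v$ otherwise. Flipping forward coordinates moves up when $f(v)=1$ and down when $f(v)=0$. So if such a move changes the value of $f$, it exhibits a violated pair. For $t\ge0$, define:
\begin{itemize}
\item $\alpha_t(v)$, the probability that flipping a uniform set of $t$ forward coordinates of $v$ \emph{changes} the value of $f$;
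\item $\beta_t(v)$, the probability that flipping a uniform set of $t$ backward coordinates of $v$ \emph{preserves} the value of $f$.
\end{itemize}
Each is defined to be $0$ if $v$ has fewer than $t$ coordinates of the relevant kind. Note that $\alpha_0(v)=0$ and $\beta_0(v)=1$. For $0\le j\le\ell$, put
\[
A_j(v)=2^{-j}\sum_{t=1}^{2^j}\alpha_t(v)\qquad\text{and}\qquad B_j(v)=2^{-j}\sum_{t=0}^{2^j-1}\beta_t(v).
\]

The procedure $\texttt{probe}(v,j)$ queries $f(v)$ and picks $t\in[2^j]$ uniformly. If $v$ has at least $t$ forward coordinates, it flips a uniform set of $t$ of them, queries the resulting point, and rejects if the value has changed. It rejects with probability exactly $A_j(v)$.

\begin{definition}
A point $v$ is \emph{exposed} if $\sum_{j=0}^\ell A_j(v)\ge1/4$. The \emph{persistence} $\rho(v)$ is the largest $j\in\{0,\dots,\ell\}$ such that $\sum_{i=j}^\ell B_i(v)\ge1/2$. It exists because $B_0(v)=1$.
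\end{definition}

A walk of length $t$ crosses a given edge with probability proportional to $t$, so we need a version of persistence that is weighted by length.

\begin{lemma}\label{lem:weighted}
Every point $u$ satisfies $\displaystyle\sum_{j=\rho(u)}^\ell4^{-j}\sum_{t=1}^{2^j}t\,\beta_{t-1}(u)\ge\frac1{64}$.
\end{lemma}

\begin{proof}
Write $\rho=\rho(u)$. For $t\in[L]$, let $P_t\le L$ be the least power of two that is at least $\max\{t,2^\rho\}$. The coefficient of $\beta_{t-1}(u)$ in $\sum_{j=\rho}^\ell B_j(u)$ is at most $2/P_t$. Therefore
\[
\sum_{t=1}^L\frac{\beta_{t-1}(u)}{P_t}\ge\frac14 .
\]
The terms with $t\le2^\rho/8$ contribute at most $1/8$ to this sum, and every other $t$ has $t/P_t\ge1/8$. In the sum that we want to bound, the coefficient of $\beta_{t-1}(u)$ is at least $t/P_t^2$. That sum is thus at least $\frac18\cdot\frac18$.
\end{proof}

Assign each violated edge to its endpoint of smaller persistence, breaking ties arbitrarily. Let $d(v)\le n$ be the number of edges assigned to $v$. This assignment is used only in the analysis. The next lemma shows that probes from $v$ detect the edges assigned to it.

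\begin{lemma}\label{lem:probe}
For every $v$ there are numbers $a_0(v),\dots,a_\ell(v)$ such that
\[
0\le a_j(v)\le\min\Big\{A_j(v),\,\frac{2^j}{\sqrt n}\Big\}\qquad\text{and}\qquad\sum_{j=\rho(v)}^\ell2^{-j}a_j(v)\ge\frac{\sqrt{d(v)}}{128\,n}.
\]
\end{lemma}

\begin{proof}
Let $d=d(v)$. If $d=0$, take all $a_j(v)=0$. Otherwise let $n_v\ge d$ be the number of forward coordinates of $v$. Choose a set $S$ of $\lceil\sqrt d\,n_v/n\rceil\le d$ directions of edges assigned to $v$. For $s\in S$, the point $u_s=v^{\oplus s}$ has $f(u_s)\ne f(v)$ and $\rho(u_s)\ge\rho(v)$. Its backward coordinates are exactly the forward coordinates of $v$ other than $s$.

Let $1\le t\le n_v$, and let $\bZ$ be a uniform set of $t$ forward coordinates of $v$. For each $s\in S$,
\[
\Pr[s\in\bZ]=\frac t{n_v}\ge\frac{t\sqrt d}{n|S|}.
\]
Condition on $s\in\bZ$. Then $v^{\oplus\bZ}$ is obtained from $u_s$ by flipping a uniform set of $t-1$ backward coordinates, so $f(v^{\oplus\bZ})\ne f(v)$ with probability $\beta_{t-1}(u_s)$. The conditional probability that $\bZ$ contains another element of $S$ is at most
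\[
(|S|-1)\frac t{n_v}\le\frac{t\sqrt d}n\le\frac t{\sqrt n}.
\]
The events $\bZ\cap S=\{s\}$ are disjoint for different $s$. Writing $(y)_+=\max\{y,0\}$, we obtain
\[
\alpha_t(v)\ \ge\ \gamma_t:=\frac{t\sqrt d}{n}\cdot\frac1{|S|}\sum_{s\in S}\Big(\beta_{t-1}(u_s)-\frac t{\sqrt n}\Big)_+ .
\]
This also holds for $t>n_v$, since then every $\beta_{t-1}(u_s)$ is $0$.

Set $a_j(v)=2^{-j}\sum_{t=1}^{2^j}\gamma_t$. As $0\le\gamma_t\le\min\{\alpha_t(v),t/\sqrt n\}$, the first claim follows. For the second, fix $s\in S$. Using $\rho(u_s)\ge\rho(v)$, Lemma~\ref{lem:weighted} and $\sum_{t\le2^j}t^2\le8^j$, we get
\[
\sum_{j=\rho(v)}^\ell4^{-j}\sum_{t=1}^{2^j}t\Big(\beta_{t-1}(u_s)-\frac t{\sqrt n}\Big)_+\ge\frac1{64}-\sum_{j=0}^\ell\frac{2^j}{\sqrt n}\ge\frac1{64}-\frac{2L}{\sqrt n}\ge\frac1{128}.
\]
Average over $s\in S$ and multiply by $\sqrt d/n$.
\end{proof}

\subsection{Sampling by binary search}

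For a path $p$ and $0\le t\le n$, let $p_t$ be its point of weight $t$. The \emph{value at position} $t\in\mathbb Z$ is $f(p_t)$ if $0\le t\le n$. By convention it is $0$ for $t<0$ and $1$ for $t>n$. The following procedure makes at most $\ell$ queries.

\begin{framed}
\noindent$\texttt{search}$:
\begin{enumerate}
\item Independently draw a uniform path $\bp$, an integer $\bK\sim\Bin(n,1/2)$, and a uniform integer $\bU\in[-2L,2L]$. Let $\bI_\ell$ be the interval of $L$ consecutive integers that starts at $\bK+\bU$.
\item For $j=\ell-1,\dots,0$, split $\bI_{j+1}$ into two halves of length $2^j$, and read the value at the first position of the upper half. Let $\bI_j$ be the lower half if this value is $1$, and the upper half if it is $0$.
\item For $j=0,\dots,\ell$, pick a uniform position $t\in\bI_j$ and output $\bw_j=\bp_t$. If $t\notin[0,n]$, leave $\bw_j$ undefined.
\end{enumerate}
\end{framed}

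\begin{lemma}\label{lem:search}
If $v$ is not exposed and $\rho(v)\le j\le\ell$, then $\Pr[\bw_j=v]=\Omega(2^{-n}L/2^j)$.
\end{lemma}

\begin{proof}
We first show that each of the $L$ intervals $I$ of length $L$ that contain $|v|$ satisfies
\begin{equation}\label{eq:window}
\Pr[\bI_\ell=I\text{ and }v\in\bp]=\Omega(2^{-n}).
\end{equation}
Whenever $\bK$ is within $L$ of $|v|$, exactly one value of $\bU$ gives $\bI_\ell=I$. Consider the $L+1$ integers $t$ that are reached from $|v|$ by taking at most $L$ steps in the direction of $n/2$ (either direction if $|v|=n/2$). Each of them is at least as close to $n/2$ as $|v|$ is, or else lies within $\sqrt n$ of $n/2$. By Fact~\ref{fact:bin}, each has $\binom nt=\Omega\big(\binom n{|v|}\big)$. Hence
\[
\Pr[\bI_\ell=I]\ge\frac{L+1}{4L+1}\cdot\Omega\Big(2^{-n}\binom n{|v|}\Big).
\]
The path is independent of $\bI_\ell$ and contains $v$ with probability $1/\binom n{|v|}$. This proves \eqref{eq:window}.

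Next, run step 2 on a uniform path through $v$, starting from an independent uniform choice among these $L$ intervals. We claim that $|v|\in\bI_j$ with probability at least $1/8$. Let $\bI^*_i$ be the interval of length $2^i$ that contains $|v|$ in the repeated halving of the starting interval. Say that \emph{level $i$ errs} if the rule in step 2, applied to $\bI^*_{i+1}$, does not select $\bI^*_i$. If none of the levels $j,\dots,\ell-1$ errs, then $\bI_j=\bI_j^*$.

The location of $|v|$ within $\bI^*_{i+1}$ is uniform and independent of the path. So the position read at level $i$ is $|v|+t$, where $t$ is uniform in $\{-2^i+1,\dots,2^i\}$. The level errs if $t\ge1$ and the value read is $0$, or if $t\le0$ and the value read is $1$. By our convention, a position outside $[0,n]$ never causes an error. If $f(v)=1$, moving up is forward and moving down is backward, so the error probability is
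\[
2^{-i-1}\Big(\sum_{t=1}^{2^i}\alpha_t(v)+\sum_{t=0}^{2^i-1}\beta_t(v)\Big)=\frac{A_i(v)+B_i(v)}2 .
\]
If $f(v)=0$ the directions are exchanged, and the error probability is
\[
2^{-i-1}\Big(\sum_{t=1}^{2^i}\beta_t(v)+\sum_{t=0}^{2^i-1}\alpha_t(v)\Big)\le\frac{A_i(v)+B_i(v)}2,
\]
where we used $\beta_{2^i}(v)\le\beta_0(v)$ and $\alpha_0(v)=0$.

Since $v$ is not exposed, $\sum_iA_i(v)<1/4$. By the maximality of $\rho(v)$, we have $\sum_{i>\rho(v)}B_i(v)<1/2$, and also $B_{\rho(v)}(v)\le1$. So the probability that some level $i\ge j$ errs is at most $\frac12\big(\frac14+\frac12+1\big)=\frac78$, which proves the claim.

Summing \eqref{eq:window} over the $L$ intervals and applying the claim gives
\[
\Pr\big[v\in\bp\text{ and }|v|\in\bI_j\big]=\Omega(2^{-n}L).
\]
On this event, step 3 outputs $\bw_j=v$ with probability $2^{-j}$.
\end{proof}

\subsection{The search-and-probe tester and its analysis}

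One round of our tester is given below. All probes use independent randomness.

\begin{framed}
\noindent$\texttt{search-and-probe}$:
\begin{enumerate}
\item Pick a uniform $\bv\in\zo^n$, and run $\texttt{probe}(\bv,j)$ for $j=0,\dots,\ell$.
\item Run $\texttt{search}$, and then run $\texttt{probe}(\bw_j,j)$ for each $j$ such that $\bw_j$ is defined.
\item Reject if any probe rejects.
\end{enumerate}
\end{framed}

A round makes $O(\log n)$ queries, and it rejects only after finding a violated pair.

\begin{proposition}\label{prop:round}
{\tt search-and-probe} rejects with probability $\Omega\big(\E_{\bv}\big[\sqrt{d(\bv)}\big]/\sqrt n\big)$, where $\bv$ is uniform in $\zo^n$.
\end{proposition}

\begin{proof}
If the point chosen in step 1 is exposed, that step rejects with probability at least $1-e^{-1/4}\ge1/5$. As $d(v)\le n$, step 1 rejects with probability at least
\begin{equation}\label{eq:exposed}
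\frac1{5\cdot2^n}\sum_{v\text{ exposed}}\sqrt{\frac{d(v)}n}.
\end{equation}

For step 2, take the numbers $a_j(v)$ from Lemma~\ref{lem:probe}, and set $a_j(\bw_j)=0$ when $\bw_j$ is undefined. Condition on the output of $\texttt{search}$. The probes are then independent, and the $j$-th one rejects with probability at least $a_j(\bw_j)$. Moreover $\sum_ja_j(\bw_j)\le2L/\sqrt n\le1$. So some probe rejects with conditional probability at least
\[
1-\exp\Big(-\sum_ja_j(\bw_j)\Big)\ge\frac12\sum_ja_j(\bw_j).
\]
Take expectations, and apply Lemma~\ref{lem:search} and then Lemma~\ref{lem:probe}. Step 2 rejects with probability at least
\begin{align}
\frac12\sum_{v\text{ not exposed}}\ \sum_{j=\rho(v)}^\ell\Pr[\bw_j=v]\,a_j(v)
&=\Omega\Big(\frac L{2^n}\Big)\sum_{v\text{ not exposed}}\ \sum_{j=\rho(v)}^\ell2^{-j}a_j(v)\notag\\
&=\Omega\Big(\frac1{2^n}\Big)\sum_{v\text{ not exposed}}\sqrt{\frac{d(v)}n},\label{eq:hidden}
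\end{align}
where the last step uses $L=\Theta(\sqrt n)$. The round rejects with probability at least the average of \eqref{eq:exposed} and \eqref{eq:hidden}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:alg}}

We use the robust directed Talagrand inequality of Khot, Minzer and Safra~\cite{KMS18}, in the form without a logarithmic loss that is due to Pallavoor, Raskhodnikova and Waingarten. They state it for red/blue colorings of the violated edges, where the color says which endpoint counts the edge.

\begin{theorem}[{\cite[Theorem 2.9]{PRW22}}]\label{thm:talagrand}
There is a universal constant $\kappa>0$ with the following property. Let $f:\zo^n\to\zo$, assign each violated edge of $f$ to one of its two endpoints in an arbitrary way, and let $d(v)$ be the number of edges assigned to $v$. Then $\E_{\bv}\big[\sqrt{d(\bv)}\big]\ge\kappa\,\eps_f$ for uniform $\bv\in\zo^n$.
\end{theorem}

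\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Run $\lceil C\sqrt n/\eps\rceil$ independent rounds of {\tt search-and-probe}, for a large constant $C$, and reject if any round rejects. This makes $O(\sqrt n\log n/\eps)$ queries and never rejects a monotone function. If $\eps_f>\eps$, then by Proposition~\ref{prop:round} and Theorem~\ref{thm:talagrand} each round rejects with probability $\Omega(\eps/\sqrt n)$. For $C$ large enough, some round rejects with probability at least $2/3$.
\end{proof}

\begin{thebibliography}{CDST15}

\bibitem[Awe85]{Awe85}
B.~Awerbuch. Complexity of network synchronization. \emph{Journal of the ACM}, 32(4), 1985.

\bibitem[BB16]{BB16}
A.~Belovs and E.~Blais. A polynomial lower bound for testing monotonicity. In \emph{STOC}, 2016. arXiv:1511.05053.

\bibitem[BCS23]{BCS23}
H.~Black, D.~Chakrabarty, and C.~Seshadhri. A $d^{1/2+o(1)}$ monotonicity tester for Boolean functions on $d$-dimensional hypergrids. In \emph{FOCS}, 2023. arXiv:2304.01416.

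\bibitem[CCC$^+$25]{CCC+25}
M.~Chen, X.~Chen, H.~Cui, W.~Pires, and J.~Stockwell. Boolean function monotonicity testing requires (almost) $n^{1/2}$ queries. arXiv:2511.04558, 2025.

\bibitem[CDST15]{CDST15}
X.~Chen, A.~De, R.~A. Servedio, and L.-Y. Tan. Boolean function monotonicity testing requires (almost) $n^{1/2}$ non-adaptive queries. In \emph{STOC}, 2015. arXiv:1412.5657.

\bibitem[CS13]{CS13}
D.~Chakrabarty and C.~Seshadhri. A $o(n)$ monotonicity tester for Boolean functions over the hypercube. In \emph{STOC}, 2013. arXiv:1302.4536.

\bibitem[CS19]{CS19}
D.~Chakrabarty and C.~Seshadhri. Adaptive Boolean monotonicity testing in total influence time. In \emph{ITCS}, 2019. arXiv:1801.02816.

\bibitem[CST14]{CST14}
X.~Chen, R.~A. Servedio, and L.-Y. Tan. New algorithms and lower bounds for monotonicity testing. In \emph{FOCS}, 2014. arXiv:1412.5655.

\bibitem[CWX17]{CWX17}
X.~Chen, E.~Waingarten, and J.~Xie. Beyond Talagrand functions: new lower bounds for testing monotonicity and unateness. In \emph{STOC}, 2017. arXiv:1702.06997.

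\bibitem[FLN$^+$02]{FLN+02}
E.~Fischer, E.~Lehman, I.~Newman, S.~Raskhodnikova, R.~Rubinfeld, and A.~Samorodnitsky. Monotonicity testing over general poset domains. In \emph{STOC}, 2002.

\bibitem[GGL$^+$00]{GGL+00}
O.~Goldreich, S.~Goldwasser, E.~Lehman, D.~Ron, and A.~Samorodnitsky. Testing monotonicity. \emph{Combinatorica}, 20(3), 2000.

\bibitem[KMS18]{KMS18}
S.~Khot, D.~Minzer, and M.~Safra. On monotonicity testing and Boolean isoperimetric-type theorems. \emph{SIAM Journal on Computing}, 47(6), 2018.

\bibitem[MO03]{MO03}
E.~Mossel and R.~O'Donnell. On the noise sensitivity of monotone functions. \emph{Random Structures \& Algorithms}, 23(3), 2003.

\bibitem[Nai26]{Nai26}
P.~Naik. Quantum copy complexity of testing monotonicity and other properties. arXiv:2611.33340, 2026.

\bibitem[PRW22]{PRW22}
R.~K.~S. Pallavoor, S.~Raskhodnikova, and E.~Waingarten. Approximating the distance to monotonicity of Boolean functions. \emph{Random Structures \& Algorithms}, 60(2), 2022. arXiv:1911.06924.

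\bibitem[Tal96]{Tal96}
M.~Talagrand. How much are increasing sets positively correlated? \emph{Combinatorica}, 16(2), 1996.

\bibitem[Yao77]{Yao77}
A.~C.-C. Yao. Probabilistic computations: toward a unified measure of complexity. In \emph{FOCS}, 1977.

\end{thebibliography}

\end{document}
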